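\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newenvironment{Proof}{\noindent\textbf{Proof.}}{$\qquad\blacksquare$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\SJ}{\mathsf SJ}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
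\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\bf\LARGE Classification of covariance algebras\\[4pt] of hyperbolic toral automorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $A,B\in SL_2(\Z)$ have traces greater than $2$. We prove that the covariance algebras $C(\T^2)\rtimes_A\Z$ and $C(\T^2)\rtimes_B\Z$ are isomorphic if and only if the finite groups $\Z^2/(A-I)\Z^2$ and $\Z^2/(B-I)\Z^2$ are isomorphic. Hence the covariance algebra does not determine an Anosov diffeomorphism up to flip conjugacy, and arbitrarily many non-isomorphic torsion-free polycyclic groups $\Z^2\rtimes\Z$ may share one group $C^*$-algebra.

The method is to construct a discontinuous conjugacy between the two systems and to move its singularities onto better and better equidistributed orbits. On such orbits the singularities can be removed, approximately, by unitaries.
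\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A homeomorphism of a compact space $X$ gives rise to a covariance algebra, the crossed product $C(X)\rtimes\Z$. Kwa\'sniewski \cite{Kw} extended this construction to irreversible systems by passing to their reversible extensions. His model examples of such extensions, topological Markov chains and solenoids, are hyperbolic. In that theory one reads properties of the algebra, such as its ideals, from the dynamics. The opposite question, when two systems have the same algebra, is Tomiyama's general isomorphism problem \cite{To2}. We solve it for the automorphisms of $\T^2$ given by matrices $A\in SL_2(\Z)$ with $\tr A>2$. The answer (Theorem \ref{main}) is
$$
C(\T^2)\rtimes_A\Z\cong C(\T^2)\rtimes_B\Z
\quad\Longleftrightarrow\quad
\Z^2/(A-I)\Z^2\cong\Z^2/(B-I)\Z^2 .
$$
Three features of this statement should be noted:
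\begin{itemize}
\item[1)] the algebras are residually finite-dimensional, have continuum many ideals and do not absorb the Jiang--Su algebra, so the classification theory of simple nuclear $C^*$-algebras does not apply to them,
\item[2)] the invariant is only the torsion subgroup of $K_1$, and it is much coarser than the conjugacy class of $A$,
\item[3)] the algebras are the group $C^*$-algebras of the torsion-free groups $\Z^2\rtimes_A\Z$, the fundamental groups of closed $3$-manifolds with Sol geometry.
\end{itemize}

A small example shows what is being claimed.
\medskip

\textbf{Example.} Let
$$
A=\begin{pmatrix}5&3\\3&2\end{pmatrix},\qquad B=\begin{pmatrix}6&5\\1&1\end{pmatrix}.
$$
Here $A$ is the square of Arnold's cat map. We have $A\equiv-I\pmod 3$ and $B\not\equiv-I\pmod 3$, so $A$ is not conjugate to $B^{\pm1}$ in $GL_2(\Z)$. Thus the two systems are not flip conjugate, and the groups $\Z^2\rtimes_A\Z$ and $\Z^2\rtimes_B\Z$ are not isomorphic. But both cokernels have order $5$, and therefore
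$$
C^*(\Z^2\rtimes_A\Z)\cong C^*(\Z^2\rtimes_B\Z).
$$
By the theorems of Tomiyama and Boyle \cite{To1}, \cite{BT}, no such isomorphism can preserve $C(\T^2)$.
\medskip

For minimal homeomorphisms it has long been known that the algebra forgets much of the dynamics, see \cite{GPS}, \cite{Ph}. Those results rest on the classification of simple algebras. So does the work of B\"onicke, Chakraborty, He and Liao \cite{BCHL}, who classified the crossed products of irrational rotation algebras by the matrices considered here. Our theorem treats the angle zero, where simplicity is lost. The closest earlier result in the non-simple case is due to Brenken \cite{Br}. He compared the algebras of the automorphisms attached to integer polynomials of low degree, with one system for each polynomial. We compare different systems having the same characteristic polynomial.

The absence of known torsion-free groups that are not determined by their reduced $C^*$-algebras was pointed out in \cite{IPV}. Among amenable groups, rigidity was proved for instance for finitely generated torsion-free $2$-step nilpotent groups \cite{ER}. Curda, Hua and Slutsky \cite{CHS} have recently found torsion-free counterexamples, which are non-amenable free products. The examples obtained here are polycyclic of Hirsch length three, and the mechanism is different.

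That mechanism is as follows. Two long, nearly equidistributed orbit segments with the same ends, length and homology class give almost unitarily equivalent representations. So the algebra hardly notices if one segment is replaced by the other. We therefore look for conjugacies that are continuous up to replacements of this kind. We use Berg's interchange technique \cite{Be}, Krieger's markers and Nasu's masking \cite[Chapter 10]{LM}, Elliott's intertwining argument, and the uniqueness theorems of Dadarlat--Eilers, Szab\'o and Hua--White \cite{DE}, \cite{Sz}, \cite{HW}. The way we cut the torus along orbits of segments is in the spirit of Putnam's excision theory \cite{Pu}.

Section 1 fixes the notation and contains the $K$-theory. In Section 2 we construct a singular conjugacy between the two tori and show that its singular set can be moved to an equidistributed one. In Section 3 we prove that equidistributed modifications are approximately inner. In Section 4 we turn discontinuous equivariant maps into approximately multiplicative maps between the covariance algebras. Section 5 combines these results in the Classification Theorem.

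\section{Preliminaries. Toral automorphisms and their abelian covers}

In this section we pass to a finite cover, which keeps track of homology classes of orbits. We then recall some hyperbolic dynamics and compare the $K$-theory of two tori.

Let $G$ be a finite abelian group. A \emph{$G$-system} is a compact metrizable space $Z$ with a homeomorphism $T$ and a free action of $G$ commuting with $T$. Invariant sets and equivariant maps are understood with respect to both $T$ and $G$. A \emph{morphism} is a continuous equivariant map. We put
$$
\A(Z)=C(Z/G)\rtimes\Z
$$
and denote the canonical unitary by $u$. A morphism $f:Z\to X$ induces a unital homomorphism $f^*:\A(X)\to\A(Z)$.

Let $Ue_n=e_{n+1}$ on $\ell^2=\ell^2(\Z)$. A point $z$ defines a representation by $\pi_z(a)e_n=a(T^nz)e_n$ and $\pi_z(u)=U^{-1}$. We have $\pi_{T^nz}=U^{-n}\pi_z(\cdot)U^n$. Conversely, a family of matrices of bounded band width which obeys this rule, and whose entries are continuous on $Z/G$, equals $(\pi_z(b))_z$ for a unique $b\in\A(Z)$. Always $\|b\|=\sup_z\|\pi_z(b)\|$.

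Let $A\in SL_2(\Z)$ and $\tr A>2$. The fixed points of $A$ in $\T^2$ form a group isomorphic to $\Z^2/(A-I)\Z^2$, of order $\tr A-2$. If we identify it with $G$ and let it act by translations, then $X=(\T^2,A)$ becomes a $G$-system. We call such a system a \emph{torus}. The map $A-I$ conjugates $X/G$ to $(\T^2,A)$, so
$$
\A(X)\cong C(\T^2)\rtimes_A\Z .
$$
This algebra is nuclear, satisfies the UCT and has a character. By the Pimsner--Voiculescu sequence
\begin{equation}\label{K}
K_0(\A(X))\cong\Z^2,\qquad K_1(\A(X))\cong\Z^2\oplus G .
\end{equation}
Tori with the same $G$ have the same trace, hence the same entropy.

A \emph{hyperbolic system} is either a torus or a mixing edge shift of a finite graph on which $G$ acts freely. It has a unique measure of maximal entropy $\mu$. We also write $\mu$ for its image in the quotient by $G$. Two sequences \emph{agree at time $n$} if their $n$-th letters coincide. Two points of a torus agree at time $n$ if $d(T^nx,T^nx')\le\varepsilon_0$, where $\varepsilon_0$ is a fixed small constant. Orbits that agree on an interval are exponentially close away from its ends. We need two further standard facts.

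\step{Patching} (specification and shadowing, \cite[Chapter 18]{KH}). For $\delta>0$ there is $m$ such that any family of orbit segments, placed on intervals separated by gaps of length $m$, is $\delta$-shadowed by one orbit. Suppose that the segments depend continuously and equivariantly on a point of a zero-dimensional $G$-system, and that the intervals are given by visits to clopen sets. Then the resulting orbit can be taken to define a morphism. Indeed, one fills the gaps in a locally constant way and uses the uniqueness of shadowing.

\step{Markov codings.} For a nonempty finite invariant set $Q$ in a torus $X$ there is a $G$-invariant Markov partition into parallelograms whose sides lie on the stable and unstable lines through $Q$, see \cite{Ad} and \cite[Expos\'e 10]{FLP}. It gives a finite-to-one morphism $\pi:\Sigma\to X$ from a mixing edge shift, which is bijective over the complement of those lines. We call $\pi$ a \emph{coding with boundary $Q$}. For $Q=G$ one can take the lift of the Adler--Weiss partition of $X/G$ into two parallelograms. Its $2\times2$ transition matrix has the same characteristic polynomial as $A$, see \cite{AW}, \cite{Ad}.
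\medskip

A \emph{horseshoe} is a proper closed invariant subset of a hyperbolic system which is conjugate to a finite disjoint union of irreducible shifts of finite type. Finite invariant sets are included. A horseshoe is locally maximal, has $\mu$-measure zero, and has smaller entropy than the ambient system. If $\OO$ is a neighbourhood of $\mu$ among the probability measures on $X/G$, we call a horseshoe \emph{$\OO$-good} when all its $T$-invariant probability measures project into $\OO$. For small $\OO$, an $\OO$-good horseshoe misses any given proper closed invariant set, since a nonempty intersection would carry an invariant measure.

\begin{lem}\label{horse}
Let $X$ be a hyperbolic system, $\OO$ a neighbourhood of $\mu$, and $h_0<h_{top}(X)$. There are disjoint nonempty $\OO$-good horseshoes $W,Q,P$ such that $h_{top}(W)>h_0$, the sets $Q$ and $P$ are finite, and there is a morphism $W\cup Q\to P$. The $T$-invariant probability measures on these sets can be taken arbitrarily close to $\mu$ on $X$.
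\end{lem}
\begin{Proof}
This is the usual construction of horseshoes. Let $X$ be an edge shift, and fix a vertex and a cycle. Consider the loops of length $l$ at this vertex which begin with a fixed word running along the cycle for about $\sqrt l$ steps, contain no other run of length $\sqrt l/2$ along a translate of the cycle, and have block frequencies close to those of $\mu$. By the Shannon--McMillan--Breiman theorem their number is $\exp\big(l(h_{top}(X)-o(1))\big)$.

Concatenations of these loops are uniquely decipherable. Together with their translates they form a copy of $G\times(\text{tower of height }l\text{ over a full shift})$. Use one loop for $Q$, another for $P$, and the rest for $W$. For a torus, map these sets down by a Markov coding. They miss the preimage of its boundary, so the coding is injective on them.
\end{Proof}

Kasparov products are written from left to right.

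\begin{lem}\label{KKlem}
Let $X$ and $Y$ be tori with the same group $G$. There is an invertible $\alpha\in KK(\A(Y),\A(X))$, preserving the class of the unit, such that $\alpha\cdot[f^*]=[g^*]$ for all morphisms $f:Z\to X$ and $g:Z\to Y$ from a zero-dimensional $G$-system.
\end{lem}
\begin{Proof}
Let $M_Z$ be the mapping torus of $Z/G$. The Connes--Thom isomorphism gives a natural odd $KK$-equivalence between $\A(Z)$ and $C(M_Z)$, see \cite{Bl}. It sends $[1]$ to the class of the projection $M_Z\to\T$. So we may work with mapping tori.

The closed orientable $3$-manifold $M_X$ has maximal abelian cover $X\times\R$, and $H_1(M_X)=\Z\times G$, $H_2(M_X)=H_3(M_X)=\Z$. Its $K$-homology is therefore $K_0=\Z[\mathrm{pt}]\oplus\Z$ and $K_1=(\Z\times G)\oplus\Z$. We choose the last summand in the kernel of the projection to $K_1(\T)$. The same holds for $M_Y$. By the UCT the resulting isomorphism $K_*(M_X)\to K_*(M_Y)$ is induced by a $KK$-equivalence $\alpha$. Since $K^1=\mathrm{Hom}(K_1,\Z)$, it matches the classes of the two projections.

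As $\dim M_Z\le1$, the maps $M_Z\to M_X$ and $M_Z\to M_Y$ factor up to homotopy through one finite graph $L$. Both abelian covers pull back to $Z\times\R\to M_Z$. By continuity of \v Cech cohomology we may choose $L$ so that the two homomorphisms $H_1(L)\to\Z\times G$ coincide. Since $KK(C(M_Y),C(L))=\mathrm{Hom}(K_*(L),K_*(M_Y))$, the assertion follows.
\end{Proof}

\section{Singular conjugacies}

We now introduce equivariant bijections that may carry information arbitrarily far along orbit segments near a horseshoe, and only boundedly far elsewhere. The main result of the section is that this horseshoe can be exchanged for another one.

\subsection{Definition and basic properties}

Let $S$ be a horseshoe in $X$. Fix a small closed $G$-invariant neighbourhood $\VV$ with $S=\bigcap_nT^n\VV$. A time $n$ is a \emph{tick} of $x$ if $T^nx\notin\VV$. One should think of a clock that stops while the orbit follows $S$. Let $X_S$ be the set of points with infinitely many ticks in both directions. It contains every closed invariant set disjoint from $S$.

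An orbit segment without ticks is very close to an orbit of $S$ away from its ends. Hence a change of $\VV$ moves ticks by a bounded distance, and affects only the constants below. For the same reason, if two orbits agree on an interval, the number of ticks of one on that interval is bounded in terms of the number of ticks of the other.

\begin{defn}
An equivariant map $h:X_S\to Y_{S'}$ is \emph{local} if there is $r$ such that
\begin{itemize}
\item[(L1)] every interval containing $r$ ticks of $x$ contains a tick of $h(x)$,
\item[(L2)] if $x$ and $x'$ agree on an interval containing $r$ ticks of $x$ on each side of $n$, then $h(x)$ and $h(x')$ agree at $n$.
\end{itemize}
A bijection is \emph{bi-local} relative to $S,S'$ if it and its inverse are local. It is a \emph{link} if in addition $S$ and $S'$ are isomorphic $G$-systems.
\end{defn}

Local maps are continuous, and a composition of local maps is local.

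\begin{lem}\label{basic}
\emph{i)} Let $h$ be bi-local relative to $S,S'$, and let $W$ be a horseshoe disjoint from $S$. Then $h(W)\cong W$, and $h,h^{-1}$ satisfy \emph{(L1)} and \emph{(L2)} relative to $S\cup W$ and $S'\cup h(W)$.

\emph{ii)} A coding $\pi$ with boundary $Q$ is bi-local relative to $\pi^{-1}(Q)$ and $Q$.
\end{lem}
\begin{Proof}
i) The map $h$ is continuous and injective on $W$. Condition (L2) persists because there are fewer ticks. Suppose that $h(x)$ has no ticks, in the new sense, on an interval. If it stays near $S'$ there, we apply the old (L1). If it stays near $h(W)$, it agrees away from the ends with some $h(w)$, $w\in W$. Then $x$ agrees with $w$ away from the ends, by (L2) for $h^{-1}$. In both cases $x$ has boundedly many ticks on the interval. The argument for $h^{-1}$ is the same.

ii) Only (L2) for $\pi^{-1}$ needs proof. Suppose that $x,x'$ agree on $[-a,b]$ and have different symbols at time $0$. The short segment joining them meets the boundary of a parallelogram, say a stable side. The point of intersection stays near $Q$ from a uniformly bounded time on, and it agrees with $x$ on $[0,b]$. So $x$ has boundedly many ticks in $[0,b]$. For an unstable side use $[-a,0]$.
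\end{Proof}

We shall use part i) freely to enlarge singular sets. We write
$$
x\equiv x'\quad(S;R,N)
$$
if every time at which $x$ and $x'$ disagree lies in an interval of length $N$ on which each of them has at most $R$ ticks. This is a closed relation. It survives enlarging $S$ or $R$ and decreasing $N$. We are interested in the case where $N$ is much larger than $R$.

\begin{lem}\label{equiv}
The relation $\equiv$ is transitive and is preserved by bi-local maps, also relative to enlarged singular sets, provided that $R$ is replaced by a larger constant. This constant does not depend on $N$.
\end{lem}
\begin{Proof}
Let $x\equiv x'$ and let $I$ be an interval of length $N$. The intervals provided by the definition cover an initial and a final part of $I$, each with at most $R$ ticks. On the rest of $I$ the orbits agree. So the numbers of ticks of $x$ and $x'$ on $I$ are bounded in terms of each other.

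Suppose also that $x'\equiv x''$. A time of disagreement of $x,x''$ is at bounded distance from a time of disagreement of $x,x'$ or of $x',x''$. A bounded shift of the corresponding interval contains it, and by the first paragraph all three orbits have boundedly many ticks there.

Now let $h(x)$ and $h(x')$ disagree at $n$. By (L2), $x$ and $x'$ disagree at a time $n'$ separated from $n$ by at most $r$ ticks of $x$. Take the nearest such $n'$ on that side of $n$. Then $x$ and $x'$ have boundedly many ticks between $n$ and $n'$ and on the interval provided for $n'$. By (L1) for $h^{-1}$ the same is true of $h(x)$ and $h(x')$.
\end{Proof}

\subsection{Moving the singular set}

\begin{prop}\label{move}
Let $\Sigma,\Sigma'$ be mixing edge shifts with free $G$-actions. Let $h$ be bi-local relative to disjoint unions of horseshoes $S\cup Q\subset\Sigma$ and $S'\cup Q'\subset\Sigma'$, where $S\cong S'$ and $Q,Q'$ may be empty. Let $W$ be a horseshoe disjoint from $S\cup Q$ with $h_{top}(W)>h_{top}(S)$, and put $W'=h(W)$.

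Then there is $R$ such that for every $N$ there is a map $h_1$, bi-local relative to $W\cup Q$ and $W'\cup Q'$, with
$$
h_1(x)\equiv h(x)\quad(S'\cup Q'\cup W';R,N),\qquad x\in\Sigma_{S\cup Q\cup W}.
$$
\end{prop}
\begin{Proof}
The plan is to encode long $S$-words by $W$-words, to apply $h$, and to decode. The difficulty is that a code word must be suitably framed in order to be decoded, and $h$ does not respect the frames. Step 4 repairs this.

All choices are made $G$-equivariantly. We work on $\Sigma_{S\cup Q\cup W}$ and its image under $h$. The number $N$ is chosen last, and it may be assumed large.

\step{Step 0. Recoding.} Extend the isomorphism $S\to S'$ to an injective block code on $\Sigma$: apply it where a long window is a word of $S$, and elsewhere write the window as a new letter. Fix a nonempty finite invariant set $\Xi\subset\Sigma$ disjoint from $S\cup Q\cup W$, and pass to higher blocks.

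We may now assume that $S=S'$ is given by a common subgraph $\Delta$ of the graphs $\Gamma,\Gamma'$ of $\Sigma,\Sigma'$. We may also assume that $\Delta,Q,W,\Xi$ are vertex-disjoint subgraphs of $\Gamma$, and that $\Delta,Q',W'$ are vertex-disjoint subgraphs of $\Gamma'$. Edges outside $\Delta\cup Q$ are \emph{fine ticks}, and edges outside $\Delta\cup Q\cup W$ are \emph{coarse ticks}. The same terms are used in $\Gamma'$. The map $h$ is bi-local for both kinds of ticks.

\step{Step 1. Code words.} Let $m$ be such that any two vertices of $\Gamma$, or of $\Gamma'$, are joined by paths of every length at least $m$. Call a path in $\Gamma$ \emph{regular} if any $3m$ consecutive edges include a fine tick. Connecting paths in $\Gamma$ will always run in $\Xi$ except for their first and last $m$ edges.

Fix $r>3m$, larger than the locality constants, with the following property. If $x$ is regular on $[a,b)$, then each letter of $h(x)$ in $[a+r,b-r)$ is determined by the letters of $x$ within distance $r$; any $r$ consecutive ones include a fine tick; and together they determine $x$ on $[a+2r,b-2r)$. Put $K=3r$.

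Choose \emph{marks} $M_1,\dots,M_4$. Each is a $\Xi$-path with one edge outside $\Xi$ attached at each end. Their lengths are distinct and exceed $10K$. Translates of $M_j$ are also denoted by $M_j$. For a $\Delta$-path $w$ from $i$ to $j$ of length $n\ge N$, choose a path of length $n-2K$,
$$
c(w)=M_1\,(\text{connection})\,(W\text{-path})\,(\text{connection})\,M_2,
$$
called a \emph{core}. The connections have length $r$, the first mark depends only on $i$, the last only on $j$, and the $W$-path determines $w$. The entropy assumption makes this possible for large $N$.

Let $I(w)=a_i\,c(w)\,b_j$, where $a_i$ and $b_j$ are fixed connecting paths of length $K$, from $i$ and to $j$. Place $I(w)$ on $[0,n)$ and take its $h$-image on $[r,n-r)$. Complete this image by paths of length $r$ from $i$ and to $j$, depending only on these vertices, and call the result $I'(w)$. Both $I(w)$ and $I'(w)$ have the same length and endpoints as $w$, and neither contains a $\Delta$-path of length $K$. An occurrence of $I'(w)$ in $h(x)$ forces an occurrence of $c(w)$ in $x$.

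\step{Step 2. The exchanges $\theta$ and $\theta'$.} A \emph{frame} is a path $e\,p\,J\,p'\,e'$, where $e,e'$ are edges outside $\Delta$ and $p,p'$ are $\Delta$-paths of lengths $K$ and $3K$. The path $J$ is either a $\Delta$-path $w$ with $|w|\ge N$ (a \emph{plain} frame) or $I(w)$ (a \emph{coded} frame).

Consider the maximal $\Delta$-paths of length at least $K$ in a frame. A plain frame has one, of length at least $N+4K$. A coded frame has two, of lengths in $[K,2K)$ and $[3K,4K)$, in that order. Hence distinct frames overlap at most in their end edges, and exchanging $w$ with $I(w)$ in a frame neither creates nor destroys other frames. Doing this in all frames defines an involution $\theta$. Using $I'$ instead of $I$ we get an involution $\theta'$ on the side of $\Sigma'$.

\step{Step 3. Conditions on the ends of a core.} Let $c(w)$ occur in $x$. Its left end satisfies condition $\mathsf F$ if it is preceded by a path $e\,p\,a_i$ as in a coded frame. It satisfies $\mathsf F'$ if at the corresponding place $h(x)$ has a path $e\,p$ followed by the first $K+r$ edges of $I'(w)$. The conditions for the right end are defined likewise.

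The cores with both ends satisfying $\mathsf F$ correspond to the coded frames of $x$. Those with both ends satisfying $\mathsf F'$ correspond to the coded frames of $h(x)$. Each condition depends only on the end vertex of $w$, the mark at that end, and the letters outside the core up to the $5K$-th fine tick. In particular, \emph{a condition never depends on letters beyond another mark}.

Fix one of the two left conditions and call it $\mathsf L$. Call a vertex $i$ of $\Delta$ \emph{admissible} if a path $e\,p$ ends at $i$ in the relevant graph. Every irreducible component of $\Delta$ is entered by an edge outside $\Delta$. So, if $r$ was taken large enough, the admissible vertices include a whole cyclic class of each component. They therefore occur with bounded gaps along $\Delta$-paths.

For admissible $i$ there is a path $l_i$, independent of $N$, whose presence just before the first mark forces $\mathsf L$. For $\mathsf F$ this is clear. For $\mathsf F'$ take $x_0$ containing $a_iM_1$ from time $0$ on. Change $h(x_0)$ to the left of time $r$ so that it has the required form, and apply $h^{-1}$. The result still contains the mark and satisfies $\mathsf F'$. Let $l_i$ be its part to the left of the mark, back to the $5K$-th fine tick.

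\step{Step 4. Enforcing a condition.} For a $\Delta$-path $v$ with $|v|\ge N$ ending at an admissible vertex $i$, choose a path of length $|v|$,
$$
g(v)=M_1\,(\text{connection})\,(W\text{-path})\,(\text{connection})\,M_3\,(\text{connection})\,l_i .
$$
The first mark is the same as in $c(v)$, and the $W$-path determines $v$. For a given $w$ consider the list
\begin{equation}\label{list}
c(w),\quad g(v_1)c(v_1'),\quad g(v_2)c(v_2'),\quad\dots,\quad g(v_q)c(v_q').
\end{equation}
Here $w=v_jv_j'$ runs over all decompositions at admissible vertices with both parts of length at least $N$, in order of increasing $|v_j|$. All words in the list have the same length and the same first and last marks. A \emph{cell} is an occurrence of one of them whose left end does not satisfy $\mathsf L$.

For large $N$, the only long mark-free stretches in a cell are those containing its $W$-paths. So a cell or core that begins at a mark of a given cell begins either at its first mark or at the first mark of its final core. The final core of $g(v)c(v')$ satisfies $\mathsf L$, so it is not a cell. Consequently distinct cells have disjoint interiors, and the only core meeting the interior of a cell is its final core.

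Let $\xi$ replace every cell by the cyclically next word of its list. Only letters between the outer marks of cells change. By Step 3, the conditions at the ends of all cells, and of all cores outside them, are unaffected. Thus $\xi(x)$ has cells at the same places as $x$, and $\xi$ is a bijection. The mirror construction, with $M_4$ in place of $M_3$, applies to right conditions.

Let $\xi_{\mathsf F}$ be the left map for $\mathsf F$ followed by the right map for $\mathsf F$, and define $\xi_{\mathsf F'}$ likewise. We put
$$
h_1=\theta'\circ h\circ\xi_{\mathsf F'}\circ\xi_{\mathsf F}^{-1}\circ\theta .
$$
Each factor other than $h$ changes only words of length at least $N-2K$. The number of coarse ticks in these words, before and after the change, is bounded independently of $N$. Lemma \ref{equiv} gives the required relation between $h_1$ and $h$, once we start with $N+2K$ in place of $N$.

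\step{Step 5. Locality of $h_1$.} Let $\mathsf L$ and $\mathsf R$ be a left and a right condition; we allow the empty condition $\emptyset$. The \emph{$(\mathsf L,\mathsf R)$-transcript} of $x$ is obtained by \emph{reading} every core $c(w)$ whose ends satisfy them. This means that the part between the marks is overwritten by $w$, in a new alphabet, with each letter at the time it would occupy in the plain frame. The boundedly many letters that do not fit are stored in the two end positions.

The transcript determines $x$. Its ticks are the new letters and the remaining coarse ticks, so (L1) and (L2) make sense for transcripts. An unread core, a word $g(v)$ and a plain frame all have boundedly many ticks. We claim that each arrow in
$$
(\Sigma,W\cup Q)\xrightarrow{\ \theta\ }(\mathsf F,\mathsf F)\xleftarrow{\ \xi_{\mathsf F}\ }(\emptyset,\emptyset)\xrightarrow{\ \xi_{\mathsf F'}\ }(\mathsf F',\mathsf F')\xrightarrow{\ \theta'h\ }(\Sigma',W'\cup Q')
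$$
is bi-local. The constants here may depend on $N$.

For the first arrow, $\Delta$-edges are ticks in the source. The plain frames of $x$ become exactly the read cores of $\theta(x)$, with the same letters at the same times away from the ends. A bounded window decides whether a $\Delta$-path is long enough to belong to a plain frame. A coded frame of $x$ and the plain frame replacing it both have boundedly many ticks, so on either side it is seen whole. Nothing else changes, and the remaining $\Delta$-paths have bounded length and adjoin coarse ticks. This gives (L1) and (L2) in both directions.

For the middle arrows it suffices, by symmetry, to consider $\xi$ from $(\emptyset,\mathsf R)$ to $(\mathsf L,\mathsf R)$. Cores outside cells satisfy $\mathsf L$, so they are read on both sides or on neither. A cell whose right end fails $\mathsf R$ has boundedly many ticks on both sides. Suppose that its right end satisfies $\mathsf R$. Every step in \eqref{list} except the cyclic return moves a bounded number of initial letters of a read core into a word $g(v)$, and leaves the other letters read and in place. This step and its inverse are determined by boundedly many ticks at the left end of the cell. In the cyclic return $|v_q'|$ is bounded, and the resulting core $c(w)$ is unread because it fails $\mathsf L$. So again both words have boundedly many ticks. The same holds when the list has only one word, since $|w|$ is then bounded.

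For the last arrow, the read cores of $x$ correspond exactly to the plain frames of $\theta'h(x)$, again with the same letters at the same times. Outside the read cores, letters of $x$ and $h(x)$ determine each other through windows of $r$ fine ticks. Such windows do not reach past the marks of a read core or past their images, which depend only on the end vertices of $w$. Coarse ticks of $x$ and $h(x)$ are related by (L1). The rest of the action of $\theta'$ is handled as for the first arrow.

Thus $h_1$ and its inverse satisfy (L1) and (L2) relative to $W\cup Q$ and $W'\cup Q'$ on dense invariant sets. By (L2) they extend to mutually inverse local maps on $\Sigma_{W\cup Q}$ and $\Sigma'_{W'\cup Q'}$.
\end{Proof}

\subsection{Links between tori}

\begin{thm}\label{first}
Any two tori $X,Y$ with the same group $G$ are joined by a link.
\end{thm}
\begin{Proof}
Let $\pi_X:\Sigma_X\to X$ be the lifted Adler--Weiss coding. The shift $\Sigma_X$ is the $G$-extension defined by a matrix $M=\mat abcd$ over the semiring $\N[G]$. We write $G$ multiplicatively and put $\sigma=\sum_{g\in G}g$ and $\tau=\tr A=|G|+2$.

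We first compute $\tr M$ and $\det M$. For each $g$, the equation $T^nx=gx$ has $\tr A^n-2$ solutions. They give $(\tr A^n-2)/|G|$ points of $X/G$. Every periodic point of $X/G$ other than the origin has exactly one code, and $\Sigma_X/G$ has $\tr A^n$ points of period $n$. So the origin has exactly three codes, all fixed and labelled by $1\in G$. Hence
$$
\tr M=2+\sigma,\qquad\tr M^2=2+(\tau+2)\sigma .
$$
Since $\sigma^2=(\tau-2)\sigma$, we get $2\det M=(\tr M)^2-\tr M^2=2$. Thus $bc=ad-1$.

Each visit to the second vertex consists of an edge from $b$, a word in the loops $d$, and an edge from $c$. Move the name of the last edge to the first one. This is a link from $\Sigma_X$ to the extension defined by
$$
M(a,d)=\begin{pmatrix}a&ad-1\\1&d\end{pmatrix},
$$
whose singular sets are the $G$-extensions of the full shift on the loops $d$. Suppose that $a,d,e$ and $ad-1$ lie in $\N[G]$. Then
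$$
M(a,d+e)=M(a,d)\mat1e01,\qquad M(a+e,d)=\mat1e01M(a,d).
$$
So these two matrices are strong shift equivalent over $\N[G]$, and define isomorphic $G$-systems \cite{BS}.

In our case $a$ contains some $g$ and $d$ contains $g^{-1}$. Move all other terms of $d$ to $a$. If $g\ne1$, move a term $1$ from $a$ to $d$, and then move $g^{-1}$ to $a$. We arrive at $M(1+\sigma,1)$. It defines a mixing shift $\Sigma_0$ that depends only on $G$.

We now have links $\Sigma_0\to\Sigma_X$ and $\Sigma_0\to\Sigma_Y$. By Lemma \ref{horse} and Proposition \ref{move} we may assume that their singular sets in $\Sigma_0$ are disjoint and contain no fixed points of $T$. Enlarging the singular sets and composing, we get a link $k:\Sigma_X\to\Sigma_Y$ that maps the fixed points onto the fixed points. These sets are $\pi_X^{-1}(G)$ and $\pi_Y^{-1}(G)$. By Lemma \ref{basic}, $\pi_Yk\pi_X^{-1}$ is bi-local. Its singular sets are the disjoint unions of $G$ with copies of those of $k$, so it is a link.
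\end{Proof}

\begin{thm}\label{push}
Let $h$ be a link between tori $X,Y$ relative to $S,S'$, and let $P\subset X$ be a finite invariant set. Let $\OO_X,\OO_Y$ be neighbourhoods of $\mu$ on $X/G$ and $Y/G$. There are disjoint nonempty horseshoes $S_1,P_1\subset X\setminus(S\cup P)$ and a number $R$ such that
\begin{itemize}
\item[i)] $P_1$ is finite and there is a morphism $S_1\to P_1$,
\item[ii)] $S_1\cup P_1$ is $\OO_X$-good and $h(S_1\cup P_1)$ is $\OO_Y$-good,
\item[iii)] for every $N$ there is a link $h_1$ relative to $S_1$ and $h(S_1)$, equal to $h$ on $P_1$, with $h_1(x)\equiv h(x)$ $(S'\cup h(S_1);R,N)$ for $x\in X_{S\cup S_1}$.
\end{itemize}
\end{thm}
\begin{Proof}
The map $h$ is an equivariant homeomorphism between sets of full measure. It preserves entropy, so it takes $\mu$ to $\mu$. By continuity it takes measures on $X_S$ close to $\mu$ to measures close to $\mu$. Lemma \ref{horse} therefore gives $W,Q,P_1$ such that $h_{top}(W)>h_{top}(S)$ and i), ii) hold with $S_1=W\cup Q$.

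Take codings $\pi,\pi'$ with boundaries $Q$ and $h(Q)$. By Lemma \ref{basic}, Proposition \ref{move} applies to $\pi'^{-1}h\pi$. Transport the resulting map back to the tori and use Lemma \ref{equiv}. Points of $h(P_1)$ have ticks with bounded gaps. So for large $N$ and $x\in P_1$, the points $h_1(x)$ and $h(x)$ agree at all times, and hence are equal.
\end{Proof}

\section{Equidistributed modifications are approximately inner}

The aim of this section is to translate the relation $\equiv$ into approximate unitary equivalence.

In the algebra of each torus we fix increasing finite self-adjoint sets $F_n$ with union dense in the unit ball. For maps on this algebra we write $\varphi\approx_n\psi$ if $\|\varphi(a)-\psi(a)\|\le1/n$ for $a\in F_n$. We write $\varphi\sim_n\psi$ if $\Ad w\circ\varphi\approx_n\psi$ for a unitary $w$ in the codomain.

Let $Y$ be a torus. A point $y$ with $T^ny=gy$ defines an $n$-dimensional \emph{periodic representation} of $\A(Y)$, of \emph{class} $g$. Functions act diagonally by their values at $y,\dots,T^{n-1}y$, and $u$ acts as the cyclic shift. The \emph{measure} of a finite-dimensional representation is the restriction of its normalized trace to $C(Y/G)$.

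We use the following theorem of Hua and White \cite{HW}. Let $\B$ be separable, unital, exact and satisfy the UCT. Two unital full nuclear homomorphisms from $\B$ to a norm ultraproduct of matrix algebras are unitarily equivalent if they agree on the trace, on $K_0$, and on $K_0(\,\cdot\,;\Z/q)$ for all $q\ge2$.

\begin{lem}\label{FD}
For every $k$ there is a neighbourhood $\OO$ of $\mu$ with the following property. If $\sigma,\sigma'$ are finite sums of periodic representations with the same dimension, the same total class, and measures in $\OO$, then $\sigma\sim_k\sigma'$.
\end{lem}
\begin{Proof}
Otherwise there are counterexamples $\sigma_j,\sigma_j'$ whose measures tend to $\mu$. As in Lemma \ref{KKlem}, $KK(\A(Y),\C)\cong K_1(M_Y)$, and a periodic representation corresponds to the homology class of its closed orbit. This class is determined by $n$ and $g$. So $\sigma_j$ and $\sigma'_j$ have the same $KK$-class.

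A product of matrix algebras has $K_1=0$, and its $K_0$ is a pure subgroup of $\prod\Z$. Hence $(\sigma_j)$ and $(\sigma_j')$ agree on $K_0$ with all coefficients. Both limit traces restrict to $\mu$. Since $\mu$-almost every point is aperiodic, both equal the canonical faithful trace, and the two maps into the ultraproduct are full. The theorem of Hua and White gives a contradiction.
\end{Proof}

Let $a_1,a_2$ be the coordinate functions of $Y/G\cong\T^2$. The \emph{measure} of an orbit segment is its empirical measure projected to $Y/G$.

\begin{lem}\label{window}
For $\varepsilon>0$ there are $m$, $\delta>0$ and a neighbourhood $\OO_0$ of $\mu$ with the following property. Suppose that the orbits of $y,y'\in Y$ are $\delta$-close at the first $m$ and last $m$ times of an interval $I$, and that both have measure in $\OO_0$ on $I$. Then there is a unitary $V$ on $\ell^2(I)$, fixing the first and last basis vectors, such that
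$$
\|V\pi_y(a_i)V^*-\pi_{y'}(a_i)\|<\varepsilon\ \text{ on }\ell^2(I),\qquad\|[V\oplus1,U]\|<\varepsilon .
$$
\end{lem}
\begin{Proof}
Let $I=[0,n)$, with $m$ large and $\delta$ small. By patching there is an orbit segment $\beta$ of a fixed length $L\ge2m$ which begins like $y$ on $[0,m)$ and ends like $y$ on $[n-m,n)$, up to $\delta$. It can be taken from a finite list. If $\OO_0$ is small, then $n$ is large and $y$ follows a translate $g\beta$, up to $\delta$, on some interval $[i,i+L)\subset[m,n-m)$.

We apply Berg's interchange. For $0\le s<m$, change the basis $e_s,e_{i+s}$ by a matrix moving slowly in $U(2)$ from the identity to the flip. Do the same with $e_{i+L-m+s},e_{n-m+s}$. In the new basis the operators $\pi_y(a_1),\pi_y(a_2)$ are almost diagonal. Up to $O(1/m)$, the shift on $I$ becomes the sum of two cycles and a path of length $L$ from $e_0$ to $e_{n-1}$.

The path follows $\beta$. By the closing lemma the cycles are close to periodic representations, of classes $g$ and $g^{-1}$ and of total dimension $n-L$. The measure of their sum is close to that of $y$ on $I$. The same applies to $y'$ with the same $\beta$. Let $V$ identify the two paths, and let it be given on the cycles by Lemma \ref{FD}.
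\end{Proof}

\begin{thm}\label{inv}
For every $k$ there is an open convex neighbourhood $\OO$ of $\mu$ with the following property. For every $\OO$-good horseshoe $S\subset Y$ and every $R$ there is $N$ such that $f^*\sim_kf'^*$ whenever $f,f':Z\to Y$ are morphisms from a zero-dimensional $G$-system and
$$
f(z)\equiv f'(z)\quad(S;R,N)\qquad\text{for all }z\in Z .
$$
\end{thm}
\begin{Proof}
Since $f^*$ and $f'^*$ are homomorphisms, it is enough to match $u,a_1,a_2$ up to $2\varepsilon$ for a suitable $\varepsilon$. Take $m,\delta,\OO_0$ from Lemma \ref{window}. Choose $\delta'$ much smaller than $\delta$ and $\varepsilon$, with patching constant $m'$, and then choose $\OO$. We do this so that a segment with measure in $\OO$ is much longer than $m+m'$, and keeps its measure in $\OO_0$ when all its points are moved by a few $\delta'$ and $4(m+m')$ of them are changed arbitrarily.

\step{The region of disagreement.} Choose a $G$-invariant clopen set $D\subset Z$ which contains all $z$ with $f(z),f'(z)\in\VV$, and on which $f,f'$ take values in a slightly larger isolating neighbourhood of $S$. Consider the intervals of length $N$ containing at most $2R$ times $n$ with $T^nz\notin D$. Extend each by a constant in both directions, and let $\Omega(z)$ be their union. The constant is chosen so that the orbits of $f(z)$ and $f'(z)$ are $\delta'$-close outside $\Omega(z)$ and at the first and last $m$ times of each of its components.

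A subinterval of $\Omega(z)$ of length at most $N$ has a number of times outside $D$ bounded independently of $N$. Long segments in an isolating neighbourhood have measures close to invariant measures of $S$. Hence, for large $N$, both orbits have measure in $\OO$ on every subinterval of $\Omega(z)$ of length at least $N/100$.

\step{Tiling.} Code $Z/G$ by a clopen partition on whose pieces the projections of $f,f'$ vary by less than $\delta'$. Apply Krieger's marker lemma \cite[Lemma 10.1.8]{LM} with $N_1=\lfloor N/20\rfloor$. The markers are at least $N_1$ apart. Around a time at distance at least $N_1$ from all markers, the word of radius $N_1$ has a period smaller than $N_1$. Among such times, mark also those at which the least period word is lexicographically first among its rotations.

Cut each component of $\Omega(z)$ at the markers lying farther than $N_1$ from its ends. Every tile either has length between $N_1$ and $6N_1$, or is one period of a periodic stretch of $\Omega(z)$ of length $2N_1$. In the second case its measure is $\delta'$-close to that of a long union of periods. The same alternatives, with $N_1/2$ as the lower bound, hold for the interval between the midpoints of two adjacent tiles. So on all these intervals both orbits have measures $\delta'$-close to $\OO$. Since $\mu$ has no atoms, the intervals are much longer than $m+m'$, provided the partition is fine enough.

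\step{Two rounds.} By patching, choose a morphism $f''$ which follows $f'$ within distance $m$ of the cuts, and follows $f$ at distance more than $m+m'$ from them. Lemma \ref{window} applies to $f(z),f''(z)$ on the intervals between midpoints, and to $f''(z),f'(z)$ on the tiles. Outside these intervals the respective orbits are $2\delta'$-close.

In each round the intervals are disjoint, have bounded length, and are determined by clopen subsets of $Z/G$. We choose the unitaries $V$ in a locally constant way, and their direct sum defines a unitary in $\A(Z)$. Each $V$ fixes the end vectors of its interval, so the errors form direct sums too. Each round costs at most $\varepsilon$.
\end{Proof}

\section{From equivariant maps to maps of covariance algebras}

The maps that we obtain from links will be continuous only on a zero-dimensional extension $\widehat X$ of the torus. In this section we conjugate the induced homomorphisms, approximately, from $\A(\widehat X)$ into $\A(X)$. In the proofs, $\approx$ without an index denotes an estimate that becomes as good as required when the index in the hypothesis is large.

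\subsection{Approximately multiplicative maps}

Let $\B$ be the algebra of a torus. A map $\varphi$ on $\B$ is \emph{$n$-multiplicative} if it is unital, completely positive, and $\|\varphi(ab)-\varphi(a)\varphi(b)\|\le1/n$ for $a,b\in F_n$.

Such maps have $KK$-classes for large $n$, cf. \cite{DE}. We recall why. Let $\B_n$ be the universal algebra generated by an $n$-multiplicative image of $\B$, so that $\B=\varinjlim\B_n$. By the UCT and \eqref{K}, the functor $KK(\B,\cdot)$ commutes with inductive limits and with products of stable algebras. So the identity of $\B$ lifts to an element of $KK(\B,\B_{n_0})$ preserving the unit class, for some $n_0$. Multiplying by this element defines $[\varphi]\in KK(\B,E)$ for an $n_0$-multiplicative $\varphi:\B\to E$. It also defines $[\psi^0,\psi^1]\in KK(\B,J)$ for a \emph{pair} of such maps into $M(J)$ that agree modulo $J$.

These classes are natural and homotopy invariant. Close, sufficiently multiplicative maps have the same class, by the linear homotopy. For stable algebras $J_j$ we have
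\begin{equation}\label{prod}
KK\Big(\B,\prod J_j\Big/\bigoplus J_j\Big)=\prod KK(\B,J_j)\Big/\bigoplus KK(\B,J_j),
\end{equation}
and the limit of an asymptotically multiplicative sequence has the class given by the classes of its terms. Applying this to a sequence of counterexamples shows that $[\psi\vartheta]=[\vartheta]\cdot[\psi]$ once the map or pair $\psi$ is sufficiently multiplicative, depending only on $\vartheta$.

Fix a faithful unital representation $\rho$ of $\B$ on $\ell^2$, of infinite multiplicity. Let $\B_*$ be the kernel of a character. Then $KK(\B_*,\cdot)$ is the summand of $KK(\B,\cdot)$ consisting of the classes that annihilate $[1]$. For a separable algebra $E$ we use three facts.
\begin{itemize}
\item The representation $1\otimes\rho:\B_*\to M(E\otimes\KK)$ is absorbing \cite{Ka}.
\item Every class in $KK(\B_*,E)$ is given by a Cuntz pair $(\rho',1\otimes\rho)$, see \cite{Th}.
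\item If a Cuntz pair of absorbing representations has class zero, they are asymptotically conjugate by a path of unitaries in $1+E\otimes\KK$ starting at $1$, see \cite[Theorem A]{Sz}. This sharpens the stable uniqueness theorem of Lin and Dadarlat--Eilers.
\end{itemize}

Let $J=C_0(\Lambda)\otimes\KK(\ell^2)$, with $\Lambda$ locally compact and second countable, and put $\SJ=C_0((0,1),J)$. A map $\psi:\B\to M(J)$ is \emph{$n$-ample} if there is an isometry $v$ on $\ell^2$, constant over $\Lambda$, with $\|\psi(a)v-v\rho(a)\|\le1/n$ for $a\in F_n$. A \emph{path} is a family of maps $\gamma_s:\B\to M(J)$, $s\in[0,1]$, such that $\gamma_s(a)-\gamma_0(a)$ is a continuous $J$-valued function of $s$. A \emph{loop}, paired with the constant loop, has a class in $KK(\B,\SJ)$.

\begin{lem}\label{UE}
For every $k$ there is $n$, independent of $\Lambda$, such that the following hold for every $n$-multiplicative and $n$-ample $\psi^0:\B\to M(J)$.
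\begin{itemize}
\item[i)] If $(\psi^0,\psi^1)$ is an $n$-multiplicative pair of class zero, then $\psi^1\approx_k\Ad V\circ\psi^0$ for a unitary $V$ connected to $1$ in $1+J$.
\item[ii)] Every element of $KK(\B,\SJ)$ that annihilates $[1]$ is the class of a $k$-multiplicative loop at $\psi^0$.
\end{itemize}
\end{lem}
\begin{Proof}
i) Take a sequence of counterexamples $(\psi_j^0,\psi_j^1,J_j)$ with $n\to\infty$. It defines a Cuntz pair over $\prod J_j/\bigoplus J_j$, of class zero by \eqref{prod}. Pass to a separable coefficient subalgebra over which the pair is defined and has class zero. Add $1\otimes\rho$ to both maps, apply the third fact above, and lift a unitary from the path. For large $j$ we get
$$
\psi^1_j\oplus\rho\approx\Ad V_j\circ(\psi^0_j\oplus\rho),
$$
with $V_j$ connected to $1$ in $1+M_2(J_j)$. Here we used that an infinite multiple of $\rho$ is equivalent to $\rho$.

Restrict the isometry witnessing ampleness to a far tail of the copies in $\rho$. Since $\psi^1_j-\psi_j^0$ takes values in $J_j$, the restricted isometry works for both maps. So both are close to maps having $\rho$ as a direct summand on the same constant subspace. An equivalence $\rho\oplus\rho\cong\rho$ on that subspace gives one constant unitary that carries $\psi^i_j\oplus\rho$ close to $\psi^i_j$ for $i=0,1$. Conjugating $V_j$ by it gives a contradiction.

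ii) By the second fact, the class is given by a loop of homomorphisms $\rho_s$ at $\rho$. Part i), applied over the contractible algebra $C_0((0,1],J)$, gives $\rho_s\approx\Ad V_s\circ\rho$ with $V_0=1$. Conjugate $\psi^0$ by $vV_sv^*+1-vv^*$ and close the resulting path by a short linear segment. Up to reparametrization this loop is close to the direct sum of $\rho_s$ and a constant map. So it has the required class.
\end{Proof}

\subsection{The cut torus $\widehat X$}

Let $X$ be a torus and $Z_0=X/G$. Choose a closed stable segment $K_1\subset Z_0$ through a point with dense forward orbit, and a closed unstable segment $K_2$ through a point with dense backward orbit. The iterates of $K_i$ are pairwise disjoint. We call the iterates of $K_1$ and $K_2$ the \emph{cuts}.

Let $\eta_i$ be a bounded function, continuous off $K_i$, with limit zero on one side of $K_i$. On the other side let its limit be continuous, positive inside $K_i$, and zero at the endpoints. For $i=1,2$ let $C(Z_i)$ be generated by $C(Z_{i-1})$ and the functions $\eta_i\circ T^n$, all regarded as functions on the complement of the cuts. Thus $Z_i$ is $Z_{i-1}$ slit along the iterates of $K_i$.

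Every point of $Z_0$ lies in arbitrarily small parallelograms whose sides are interior to cuts. These define clopen subsets of $Z_2$, and the fibres of $Z_2\to Z_0$ are finite. So $Z_2$ is zero-dimensional. We put $\widehat X=Z_2\times_{Z_0}X$, with the projection $p:\widehat X\to X$. We have
$$
\A(X)\subset C(Z_1)\rtimes\Z\subset C(Z_2)\rtimes\Z=\A(\widehat X).
$$
A proper closed invariant subset of $X$ misses the cuts, so it lifts homeomorphically to $\widehat X$.

Fix $i\in\{1,2\}$ and write $E_0\subset E_1$ for the $i$-th of these inclusions. Let $\Lambda\subset Z_i$ be the preimage of $K_i$. Let $\varsigma:\Lambda\to\Lambda$ be the retraction onto the side $\eta_i=0$ along the fibres over $Z_{i-1}$. The points $T^nz$ and $T^n\varsigma z$ differ only in the coordinate $\eta_i\circ T^{-n}$. Hence
\begin{equation}\label{asym}
d(T^nz,T^n\varsigma z)\to0\quad\text{as }|n|\to\infty,\quad\text{uniformly on }\Lambda .
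\end{equation}
Put $J=C(\Lambda)\otimes\KK$, and define $\pi^0,\pi^1:E_1\to M(J)$ by $\pi^0(e)(z)=\pi_z(e)$ and $\pi^1(e)(z)=\pi_{\varsigma z}(e)$. By \eqref{asym}, the \emph{jump} $\partial=\pi^1-\pi^0$ takes values in $J$. Inspecting Fourier coefficients shows that $\ker\partial=E_0$.

Let $H$ be the algebra of pairs $(e,\gamma)$, where $e\in E_1$ and $\gamma$ is a continuous path from $\pi^0(e)$ to $\pi^1(e)$, constant modulo $J$. There is an extension
\begin{equation}\label{ext}
0\to\SJ\to H\to E_1\to0,
\end{equation}
and constant paths give an embedding $\iota:E_0\to H$. We write $E^\infty=\ell^\infty(E)/c_0(E)$. The next lemma inserts the path $\gamma$ into a thin neighbourhood of the cut.

\begin{lem}\label{retr}
There is a unital homomorphism $r:H\to E_0^\infty$ such that $r\iota$ is the inclusion. For every continuous path of unitaries $V_s\in1+J$ with $V_0=1$ there is a unitary $w\in E_1^\infty$ such that
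$$
\|r(e,\gamma)-wew^*\|\le\sup_s\|\gamma_s-V_s\pi^0(e)V_s^*\|,\qquad(e,\gamma)\in H .
$$
\end{lem}
\begin{Proof}
Choose continuous functions $c_j:Z_0\to[0,1]$ equal to $1$ on $K_i$. Their supports shrink to $K_i$, and the iterates $T^n(\operatorname{supp}c_j)$, $|n|\le3j$, are disjoint. Let $P_j$ be the projection onto $\ell^2([-j,j])$. Extend $d\in C_0((0,1],J)$ to a continuous function $[0,1]\times Z_i\to\KK$ of the same norm, vanishing at $s=0$. Define $\Theta_j(d)\in E_1$ by
$$
\pi_z(\Theta_j(d))=\sum_nU^nP_j\,d\big(c_j(T^nz),T^nz\big)P_jU^{-n}.
$$
The summands are orthogonal. By uniform continuity $\Theta=(\Theta_j)$ is a homomorphism into $E_1^\infty$, independent of the extensions. It satisfies $e\,\Theta(d)=\Theta(\pi^0(e)d)$, as one checks for $e$ of finite band width. Hence
$$
r(e,\gamma)=e+\Theta(\gamma-\gamma_0)
$$
is a homomorphism into $E_1^\infty$. The unitary $w=1+\Theta(V-1)$ gives the stated estimate.

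It remains to see that $r$ takes values in $E_0^\infty$. By \eqref{asym}, only the term $n=0$ contributes to the jump in the limit. So $\partial\Theta_j(d)(z)\to d(1,\varsigma z)-d(1,z)$ uniformly. If $d(1)=\partial e$, then $d(1,\varsigma z)=0$, and therefore $\partial(e+\Theta_j(d))\to0$. Taking $d(s)=s\,\partial e$ and iterating, we obtain $\operatorname{dist}(e,E_0)\le\|\partial e\|$ for all $e\in E_1$. Taking $d=\gamma-\gamma_0$ now finishes the proof.
\end{Proof}

\begin{lem}\label{ample}
Let $Y$ be a torus. For every $n$ there are $n'$ and a nonempty open set $O\subset Y$ with the following property. If the image of a morphism $f:\widehat X\to Y$ meets $O$, and $\psi:\A(Y)\to E_1$ is unital and completely positive with $\psi\sim_{n'}f^*$ in $\A(\widehat X)$, then $\pi^0\psi$ is $n$-ample.
\end{lem}
\begin{Proof}
By nuclearity $\rho\approx\beta\circ\lambda$, where $\lambda:\A(Y)\to M_l$ and $\beta:M_l\to B(\ell^2)$ are unital and completely positive. If $y$ has a dense orbit, then $\pi_y$ is faithful and its image contains no nonzero compact operator. By Glimm's lemma $\lambda$ is close to a compression of $\pi_y$. By strong continuity this holds for all points of a neighbourhood $O$ of $y$.

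Take $z_0\in f^{-1}(O)$ off the cuts. Then $\lambda\approx v_0^*\pi_{z_0}\psi(\cdot)v_0$ for a finitely supported isometry $v_0:\C^l\to\ell^2$. By the choice of $K_i$, there are times with $|n_j|\to\infty$ such that $T^{n_j}\Lambda$ converges to the image of $z_0$ in $Z_i$. So the isometries $U^{n_j}v_0$ compress $\pi_z\psi$ approximately to $\lambda$, uniformly in $z\in\Lambda$. Along a sparse subsequence they jointly compress it approximately to $\lambda\oplus\lambda\oplus\cdots$.

Stinespring's theorem for $\beta$ now gives a constant isometry $v$ with $v^*\pi^0\psi(\cdot)v\approx\rho$. Applying this to $a$ and $a^*a$ and using the Schwarz inequality, we get $\pi^0\psi(a)v\approx v\rho(a)$.
\end{Proof}

Taking $f=p$, we see that the restriction of $\pi^0$ to $\A(X)$ is $n$-ample for every $n$.

\subsection{Removing the cuts}

Let $X,Y$ be tori with the same group $G$, and put $\B=\A(Y)$. Call $\psi:\B\to E_1$ \emph{$n$-regular} if it is $n$-multiplicative and $\pi^0\psi$ is $n$-ample.

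\begin{lem}\label{descent}
\emph{i)} For every $n$ there is $n'$ with the following property. Let $\psi$ be $n'$-regular, and let $[\psi]$ be the image of a class $\beta\in KK(\B,E_0)$ preserving the unit. Then there is an $n$-multiplicative $\varphi:\B\to E_0$ with $\varphi\sim_n\psi$ in $E_1$ and $[\varphi]=\beta$.

\emph{ii)} For every $k$ there is $k'$ such that, for every $k'$-multiplicative $\vartheta:\A(X)\to\B$ with invertible class and every $n$, there is $n'$ with the following property. If $\psi$ is $n'$-regular and $\psi\vartheta\approx_{k'}\id$, then there is an $n$-multiplicative $\varphi:\B\to E_0$ with $\varphi\sim_n\psi$ in $E_1$ and $\varphi\vartheta\approx_k\id$. Here $\id$ denotes the inclusion of $\A(X)$.
\end{lem}
\begin{Proof}
In both cases $[\pi^0\psi,\pi^1\psi]=0$. In i) this is because $\pi^0=\pi^1$ on $E_0$. In ii) the maps $\pi^0\psi\vartheta$ and $\pi^1\psi\vartheta$ are close, so $[\vartheta]\cdot[\pi^0\psi,\pi^1\psi]=0$, and $[\vartheta]$ is invertible.

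Lemma \ref{UE} i) and a short linear segment give a path $\gamma$ from $\pi^0\psi$ to $\pi^1\psi$. Thus $\Psi=(\psi,\gamma):\B\to H$ is as multiplicative as we wish when $n'$ is large. By Lemma \ref{UE} ii) we may precede $\gamma$ by a loop of any class annihilating $[1]$, and keep this property.

In case i), the class $[\Psi]-\beta\cdot[\iota]$ annihilates $[1]$ and vanishes in $KK(\B,E_1)$. By \eqref{ext} it comes from $KK(\B_*,\SJ)$. Adding a loop, we arrange that $[\Psi]=\beta\cdot[\iota]$.

In case ii), let $\gamma$ be constant on $[\frac12,1]$. On this half, replace $\gamma_s\vartheta$ by the linear segment from $\pi^1\psi\vartheta$ to $\pi^0\psi\vartheta$. This gives a loop $\lambda$ at $\pi^0\psi\vartheta$ that is within $2/k'$ of $\gamma\vartheta$ on $F_{k'}$. Adding a loop of class $\zeta$ to $\gamma$ changes the class of $\lambda$ by $[\vartheta]\cdot\zeta$. Since $[\vartheta]$ is invertible and preserves the unit, we may assume that $\lambda$ has class zero.

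The base point of $\lambda$ is close to the restriction of $\pi^0$ to $\A(X)$. So Lemma \ref{UE} i) applies over $\SJ$ once $k'$ is large in terms of $k$ alone. It gives a loop of unitaries conjugating $\lambda$ close to the constant loop. Conjugate $\gamma$ by these unitaries. This changes neither its endpoints nor its multiplicativity, and now $\Psi\vartheta\approx_{2k}\iota$.

In both cases Lemma \ref{UE} i) over $C_0((0,1],J)$ gives $\gamma_s\approx\Ad V_s\circ\pi^0\psi$ with $V_0=1$. By Lemma \ref{retr}, $r\Psi\approx\Ad w\circ\psi$. Lift $r\Psi$ by the Choi--Effros theorem to a sequence of unital completely positive maps $\B\to E_0$, and let $\varphi$ be a far term. Since $r\iota$ is the inclusion, $\varphi$ has class $\beta$ in case i), and $\varphi\vartheta\approx_k\id$ in case ii).
\end{Proof}

\begin{defn}
An \emph{$n$-model} of a morphism $f:\widehat X\to Y$ is an $n$-multiplicative map $\varphi:\A(Y)\to\A(X)$ with invertible $KK$-class such that $\varphi\sim_nf^*$ in $\A(\widehat X)$.
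\end{defn}

\begin{thm}\label{model}
\emph{i)} For every $n$ there is a nonempty open set $O\subset Y$ such that every morphism $f:\widehat X\to Y$ whose image meets $O$ has an $n$-model.

\emph{ii)} For every $k$ there is $k'\ge k$ with the following property. For every $k'$-multiplicative $\vartheta:\A(X)\to\A(Y)$ with invertible class and every $n$, there is a nonempty open set $O\subset Y$ such that every morphism $f$ whose image meets $O$, and which satisfies $f^*\vartheta\sim_{k'}p^*$, has an $n$-model $\varphi$ with $\varphi\vartheta\approx_k\id$.
\end{thm}
\begin{Proof}
We apply Lemma \ref{descent} twice, first for $i=2$ and then for $i=1$. Lemma \ref{ample} supplies ampleness at both steps. In i) we start with $\psi=f^*$. By Lemma \ref{KKlem}, $[f^*]=\alpha\cdot[p^*]$, so we can obtain $[\varphi]=\alpha$. In ii) we start with the unitary conjugate $\psi$ of $f^*$ for which $\psi\vartheta\approx_{k'}p^*$. We may assume that $k$ and $n$ are large. Then $[\vartheta]\cdot[\varphi]=[\varphi\vartheta]=1$, so $[\varphi]$ is invertible.
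\end{Proof}

\section{The Classification Theorem}

We first turn a link into a morphism on $\widehat X$ by diverting orbits away from its singular set. After that only an intertwining argument remains.

\begin{lem}\label{trunc}
Let $S,P$ be disjoint horseshoes in a torus $X$, with $P$ finite, and let $\kappa:S\to P$ be a morphism. There are a number $R$ and, for all large $N$, morphisms $t_N:\widehat X\to X\setminus S$ with
$$
t_N(z)\equiv p(z)\quad(S\cup P;R,N),\qquad z\in\widehat X .
$$
Every periodic point outside $S$ lies in the image of $t_N$ for all large $N$.
\end{lem}
\begin{Proof}
For a small isolating neighbourhood $\VV$ of $S$, the map $\kappa$ extends to a locally constant $G$-equivariant map $\VV\to P$ commuting with $T$ where both sides are defined. Choose a $G$-invariant clopen set $D$ with $p^{-1}(S)\subset D\subset p^{-1}(\VV)$.

Consider the maximal intervals of length at least $N$ during which the orbit of $z$ stays in $D$. On each of them replace $T^np(z)$ by $\kappa(T^np(z))$, leaving a gap for patching at each finite end. Patching defines $t_N(z)$, and the relation $\equiv$ is clear.

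If some interval was changed, the orbit of $t_N(z)$ passes close to $P$, so it is not in $S$. If none was changed, then $t_N(z)=p(z)$, and $p(z)\notin S$. A periodic point outside $S$ is unchanged once $N$ exceeds its period.
\end{Proof}

\begin{thm}[Classification Theorem]\label{main}
Let $A,B\in SL_2(\Z)$ have traces greater than $2$. The following conditions are equivalent:
\begin{itemize}
\item[i)] $C(\T^2)\rtimes_A\Z\cong C(\T^2)\rtimes_B\Z$,
\item[ii)] $C^*(\Z^2\rtimes_A\Z)\cong C^*(\Z^2\rtimes_B\Z)$,
\item[iii)] $\Z^2/(A-I)\Z^2\cong\Z^2/(B-I)\Z^2$, that is, the two groups in \emph{ii)} have isomorphic abelianizations.
\end{itemize}
\end{thm}
\begin{Proof}
Conditions i) and ii) are equivalent by the Fourier transform, because the transpose of $A$ is conjugate to $A^{-1}$. They imply iii) by \eqref{K}.

Assume iii). Then $A$ and $B$ define tori $X$ and $Y$ with the same group $G$. Put $X_j=X$ for even $j$, $X_j=Y$ for odd $j$, and $\A_j=\A(X_j)$. We shall choose numbers $k_j$. Given $k_j$, let $k_j'$ be the number from Theorem \ref{model} ii) for the tori $X_j,X_{j+1}$. Put $n_j=4k_j'$, and let $\OO_j$ be the neighbourhood from Theorem \ref{inv} for $X_j$ and $n_j$.

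We construct inductively links $h_j$ from $X_{j+1}$ to $X_j$ relative to $S_j,S_j'$, and finite invariant sets $P_j$ disjoint from $S_j$ with morphisms $S_j\to P_j$. Let $t_{j,N}$ be the corresponding maps from Lemma \ref{trunc}. We also choose numbers $N_j$ and maps $\varphi_j:\A_j\to\A_{j+1}$, and put
$$
f_j=h_j\circ t_{j,N_j}:\widehat X_{j+1}\to X_j .
$$
We require that
\begin{itemize}
\item[1)] $S_j'\cup h_j(P_j)$ is $\OO_j$-good,
\item[2)] $f_j^*\sim_{n_j}(h_jt_{j,N})^*$ for all $N\ge N_j$,
\item[3)] $\varphi_j$ is an $n_j$-model of $f_j$,
\item[4)] $\varphi_j\varphi_{j-1}\approx_{k_{j-1}}\id$ if $j\ge1$.
\end{itemize}
Given 1), condition 2) holds for every large $N_j$. Indeed, by Lemmas \ref{trunc} and \ref{equiv} the two morphisms are related by $(S_j'\cup h_j(P_j);R,N_j)$, with $R$ independent of $N_j$ and $N$, and Theorem \ref{inv} applies. Moreover, the image of $f_j$ meets any given nonempty open set when $N_j$ is large. This is because the periodic points outside $S_j'$ are dense and are images of periodic points under $h_j$. So Theorems \ref{first}, \ref{push} and \ref{model} i) start the induction.

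\step{The inductive step.} Suppose that stage $j$ is complete. Choose $k_{j+1}\ge2k_j$ so that $\varphi_j(F_{k_j})$ lies within $1/k_j$ of $F_{k_{j+1}}$. This determines $\OO_{j+1}$. Apply Theorem \ref{push} to $h_j$ and $P_j$, with the neighbourhoods $\OO_{j+1}$ and $\OO_j$. Denote the resulting horseshoes by $S^+,P^+$, and the link for a given $N$ by $h^+$.

The horseshoe $S''=S_j'\cup h_j(P_j\cup S^+)$ is $\OO_j$-good. By Lemmas \ref{trunc} and \ref{equiv},
\begin{equation}\label{compare}
h_jt_{j,N}(z)\equiv h^+(p(z))\quad(S'';R,N),
\end{equation}
with $R$ independent of $N$, since both sides are related to $h_j(p(z))$. This holds first on a dense set of $z$. As the relation is closed, it holds whenever $p(z)$ is in the domain of $h^+$. Fix $N\ge N_j$ so large that Theorem \ref{inv} applies to $S''$ and $R$. Put
$$
h_{j+1}=(h^+)^{-1},\qquad S_{j+1}=h_j(S^+),\qquad S'_{j+1}=S^+,\qquad P_{j+1}=h_j(P^+).
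$$
Then 1) holds for $j+1$.

Let $O$ be the open set given by Theorem \ref{model} ii) for $\vartheta=\varphi_j$ and $n=n_{j+1}$. Choose $N_{j+1}$ so large that 2) holds, that the image of $f_{j+1}$ meets $O$, and that $t=t_{j+1,N_{j+1}}$ satisfies $t^*\sim_{n_j}p^*$. The last requirement can be met by Theorem \ref{inv}, because $S_{j+1}\cup P_{j+1}$ is $\OO_j$-good.

The image of $f_{j+1}$ is a closed invariant set disjoint from $S^+$. So $f_{j+1}$ lifts to a morphism $\hat f:\widehat X_j\to\widehat X_{j+1}$. Using in turn 3), 2), \eqref{compare} and the choice of $t$, we get
$$
f_{j+1}^*\varphi_j\ \sim_{n_j}\ (f_j\hat f)^*\ \sim_{n_j}\ (h_jt_{j,N}\hat f)^*\ \sim_{n_j}\ (h^+f_{j+1})^*=t^*\ \sim_{n_j}\ p^* .
$$
Hence $f_{j+1}^*\varphi_j\sim_{k_j'}p^*$. Theorem \ref{model} ii) provides $\varphi_{j+1}$ satisfying 3) and 4).

\step{The limit.} For $a\in F_{k_j}$, condition 4) and the choice of $k_{j+1}$ give
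$$
\|\varphi_{j+2}(a)-\varphi_j(a)\|\le\|a-\varphi_{j+1}\varphi_j(a)\|+\|\varphi_{j+2}\varphi_{j+1}\varphi_j(a)-\varphi_j(a)\|\le4/k_j .
$$
These errors are summable. So $\varphi_{2j}$ and $\varphi_{2j+1}$ converge pointwise to unital homomorphisms $\Phi:\A(X)\to\A(Y)$ and $\Phi':\A(Y)\to\A(X)$. For even $j$ and $a\in F_{k_j}$, the element $\varphi_j(a)$ is within $1/k_j$ of $F_{k_{j+1}}$. Hence $\Phi'\varphi_j(a)$ is within $O(1/k_j)$ of $\varphi_{j+1}\varphi_j(a)$, and so of $a$. Thus $\Phi'\Phi=\id$. In the same way $\Phi\Phi'=\id$.
\end{Proof}

\begin{corl}
For every $k\ge1$ there are $2^{k-1}$ Anosov automorphisms of $\T^2$, no two of them flip conjugate, with isomorphic covariance algebras. The corresponding torsion-free polycyclic groups $\Z^2\rtimes\Z$ are pairwise non-isomorphic and have isomorphic group $C^*$-algebras.
\end{corl}
\begin{Proof}
Let $n$ be a product of $k$ distinct primes. For $bc=n$ put
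$$
A_{b,c}=\begin{pmatrix}1&1\\0&1\end{pmatrix}^b\begin{pmatrix}1&0\\1&1\end{pmatrix}^c=\begin{pmatrix}bc+1&b\\c&1\end{pmatrix}.
$$
The cokernel of $A_{b,c}-I$ is $\Z/b\oplus\Z/c\cong\Z/n$, so all the algebras are isomorphic.

Flip conjugacy of the automorphisms and isomorphism of the groups are both equivalent to conjugacy of the matrices in $GL_2(\Z)$ up to inversion. Conjugacy classes in $SL_2(\Z)$ of trace greater than $2$ correspond to cyclic words in the two elementary matrices above. Inversion, and conjugation by a matrix of determinant $-1$, interchange the two letters, up to reversal of the word. So the unordered pair $\{b,c\}$ is an invariant, and there are $2^{k-1}$ such pairs.
\end{Proof}

\section*{Summary}
\addcontentsline{toc}{section}{Summary}

We have shown that for $A\in SL_2(\Z)$ with $\tr A>2$ the covariance algebra of $(\T^2,A)$ remembers exactly the group of fixed points of $A$. In particular, if $\tr A-2$ is square-free, the algebra depends only on the entropy. In group-theoretic terms, the $C^*$-algebra distinguishes two groups $\Z^2\rtimes_A\Z$ of this kind only when their abelianizations differ.

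The proof has a dynamical half and an analytic half. The first produces singular conjugacies with equidistributed singular sets. The second removes the singularities by unitaries. It depends on the fact that $\T^2$ can be made zero-dimensional by cutting only along dense orbits.

Matrices with negative trace or with determinant $-1$ are not covered, since Lemma \ref{KKlem} and Theorem \ref{first} use our sign assumptions. We make no claim about tori of higher dimension, where the cuts and the Markov partitions used here are not available.

\end{document}
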